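\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\B{{\mathbb B}}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\ep{{\varepsilon}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}

\title[Wave operators for general elliptic operators]{Rigidity and sharp $L^p$-bounds of wave operators for general elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the wave operators $W_\pm$ of $H=P(D)+V$ on $\R^n$, $n\ge2$, where $P$ is an arbitrary real elliptic polynomial and $V\not\equiv0$ is a real Schwartz function. First, we prove that their high energy parts are bounded on some $L^p$ with $p\ne2$ if and only if, after a translation, $P$ is a polynomial in one homogeneous form. Second, for homogeneous $P$, we show that the range of $p$ is governed by the Gaussian curvature $K$ of $\{P=1\}$. Let zero be regular and $\int V\neq0$. In every dimension, $W_\pm$ are bounded for all $1<p<\infty$ if and only if $K$ never vanishes. In dimensions two and three, they are bounded on $L^p$ if and only if $|K|^{1-\max(p,p')/2}$ is integrable. Embedded eigenvalues are allowed throughout.
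\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The main results}
Let $n\ge2$, and let $P$ be a real polynomial of degree $m\ge2$ on $\R^n$ whose principal part is positive away from the origin. Put $H_0=P(D)$ and $H=H_0+V$, where $D=-i\nabla$ and $V\in\mathcal S(\R^n)$ is real. The \emph{wave operators}
\[
W_\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_0}
\]
exist and are complete \cite{Ag,Ho}. Because $f(H)P_{\rm ac}(H)=W_\pm f(H_0)W_\pm^*$, their $L^p$-bounds turn estimates for Fourier multipliers into estimates for functions of $H$.

The $L^2$ theory is the same for all elliptic symbols. The $L^p$ theory has been developed, as far as we know, only for radial ones. For $\Delta^2+V$ on $\R^3$, Goldberg and Green \cite{GG} obtained boundedness for $1<p<\infty$, and Mizutani, Wan and Yao \cite{MWY} obtained the weak $(1,1)$ estimate. Here we ask which elliptic operators admit an $L^p$ theory at all, and what determines the range of $p$.

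We call $P$ \emph{homothetic} if
\begin{equation}\label{homo}
P(\xi)=F\big(Q(\xi-\xi_0)\big),
\end{equation}
where $\xi_0\in\R^n$, $F$ is a polynomial in one variable, and $Q$ is a homogeneous polynomial positive on $\R^n\setminus0$. Let $E_0$ be the largest critical value of $P$. Fix $\chi\in C^\infty(\R)$, supported in $(E_0,\infty)$ and equal to $1$ near $+\infty$, and set $W_\pm^H=W_\pm\chi(H_0)$.

\begin{theorem}\label{thm1}
Let $V\not\equiv0$. For either sign, $W_\pm^H\in\B(L^p)$ for some $p\in[1,\infty]\setminus\{2\}$ if and only if $P$ is homothetic. In particular, if $P$ is not homothetic, then $W_\pm\notin\B(L^p)$ for every $p\neq2$.
\end{theorem}

Thus adding $\ep\partial_1^2$ or $\ep D_1$ to $\Delta^2$, with any $\ep\ne0$, destroys all the $L^p$-bounds with $p\neq2$, for every nonzero potential.

Now let $P$ be homogeneous, and let $K$ be the Gaussian curvature of $\Sigma=\{P=1\}$. We say that \emph{zero is a regular point of $H$} if $H\psi=0$ has no nonzero solution in $\bigcap_{s>m/2}\<x\>^sL^2$. Write $p^*=\max\{p,p'\}$.

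\begin{theorem}\label{thm2}
Let $P$ be homogeneous, let zero be a regular point of $H$, and let $\int V\ne0$. Assume either that $n\le3$, or that $n\le m$ and $\{P\le1\}$ is convex. Then for $1<p<\infty$,
\[
W_\pm\in\B(L^p)\quad\Longleftrightarrow\quad\int_\Sigma|K|^{1-p^*/2}\,dS<\infty .
\]
\end{theorem}

For example, if $H_0=\partial_1^4+\partial_2^4+\partial_3^4$ on $\R^3$, then $K\sim\xi_1^2\xi_2^2\xi_3^2$ and the range is exactly $3/2<p<3$.

To treat all dimensions we use two exponents. The first is
\[
p_K=\sup\{q\ge2:\ |K|^{1-q/2}\in L^1(\Sigma)\}.
\]
The function $K$ is analytic and not identically zero. By resolution of singularities, $p_K>2$, integrability holds exactly for $q<p_K$, and $p_K=\infty$ exactly when $K$ has no zeros. The second exponent $p_\Sigma$ is the supremum of the $q\in[2,\infty)$ for which the half-waves of $\rho=P^{1/m}$ decay as fast as spherical ones:
\begin{equation}\tag{$D_q$}
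\|e^{-is\rho(D)}f\|_{L^q}\le C_f\,s^{-(n-1)(\frac12-\frac1q)},\qquad s\ge1,\quad \hat f\in C_0^\infty(\R^n\setminus0).
\end{equation}
We shall prove that $2<p_\Sigma\le p_K$, with equality on the right if $n\le3$ or $\{P\le 1\}$ is convex.

\begin{theorem}\label{thm3}
Let $P$ be homogeneous, let zero be a regular point of $H$, and let $1<p<\infty$.
\begin{itemize}
\item[(i)] If $K$ has no zeros, then $W_\pm\in\B(L^p)$. If also $m\ge4$, then $W_\pm\in\B(L^1,L^{1,\infty})$.
\item[(ii)] In general, $W_\pm\in\B(L^p)$ if $\frac12-\frac1{p^*}<\min\big\{1,\frac{m-1}{n-1}\big\}\big(\frac12-\frac1{p_\Sigma}\big)$.
\item[(iii)] If $\int V\ne0$ and $W_\pm\in\B(L^p)$, then $p^*\le p_\Sigma$ and $p^*<p_K$.
\end{itemize}
\end{theorem}

By (iii) and interpolation, both conclusions of (i) fail as soon as $K$ has a zero and $\int V\ne0$.

\begin{remark}
(a) No assumption is made on positive eigenvalues. The regularity of zero may be replaced by $V\ge0$, and it is not needed in (iii).

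(b) For $n\le m$, parts (ii) and (iii) identify $p_\Sigma$ as the critical exponent. For $n>m$ and degenerate $K$ we obtain the range $p^*<p_\Sigma$ on bounded energy intervals, but we do not determine the exact range for the full operator. We do not treat the thresholds of inhomogeneous symbols, and we make no attempt to optimize the decay or smoothness of $V$.
\end{remark}

\subsection{Further backgrounds}
The subject began with Yajima's work \cite{Ya} on $-\Delta+V$. See Beceanu and Schlag \cite{BS} for structure formulas, and Cheng, Miao and Yao \cite{CMY} for the endpoints. For powers of the Laplacian, the papers \cite{GG,MWY} are complemented by Erdo\u gan and Green \cite{EG} in high dimensions and by Galtbayar and Yajima \cite{GY} on $\R^4$. Cheng, Soffer, Wu and Yao \cite{CSWY} treat all zero energy singularities in low dimensions. These higher order results allow rougher potentials than ours. They assume that there are no positive eigenvalues, although such eigenvalues occur for some $V\in C_0^\infty$ \cite{FSWY}.

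The known failures of $L^p$-boundedness come from thresholds \cite{MWY,CSWY}, from roughness of $V$ \cite{EGG}, or from slow decay of $V$ \cite{HT}. The obstructions found here are caused by the free symbol.

The integral in Theorem \ref{thm2} appears in the work of Randol \cite{Ra} and Svensson \cite{Sv} on Fourier transforms of convex bodies, and we use their theorem. For non-convex surfaces in $\R^3$, Erd\H os and Salmhofer \cite{ES} proved decay estimates under non-degeneracy conditions on the zero set of $K$. Our Lemma \ref{lem-osc} covers all analytic surfaces with $K\not\equiv0$.

\subsection{The ideas of the proof}
In Fourier variables, $I-W_-$ has the kernel $t(\xi,\eta)/(P(\xi)-P(\eta)-i0)$ with a smooth amplitude $t$. If $P$ is a function of a homogeneous $\rho$ of degree one, this kernel is a superposition of operators
\[
f\longmapsto\int_0^\infty\<f,e^{-is\rho(D)}\phi_2\>\,e^{-is\rho(D)}\phi_1\,ds .
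\]
They factor through a weighted $L^p$ space on the half-line, which leads to $(D_{p^*})$. Near the zeros of $K$, o-minimality replaces stationary phase, an idea we take from Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}.

For Theorem \ref{thm1} we consider the logarithmic derivative of the group speed with respect to energy, in a fixed direction. If it depends on the direction, then wave packets of nearby energies can be timed so that they pile up in one direction and stay disjoint in another. Scattering couples the two directions, and this contradicts $L^p$-boundedness as in Fefferman's theorem on the ball multiplier \cite{Fe}. If it does not depend on the direction, then a function of $P$ solves the homogeneous Monge--Amp\`ere equation, and a volume computation gives \eqref{homo}.

\subsection{Some notations}
\begin{itemize}
\item $d=n-1$, $\gamma_q=d(\frac1q-\frac12)$ and $e_\eta(x)=e^{ix\cdot\eta}$. Note that $\gamma_{q'}=-\gamma_q$.
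\item The Fourier transform is unitary. An operator $T$ has \emph{Fourier kernel} $k$ if $\widehat{Tf}(\xi)=\int k(\xi,\eta)\hat f(\eta)d\eta$.
\item $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. In exponents, $N$ is arbitrarily large and $\ep>0$ is arbitrarily small.
\item $X_k=\{f:\<x\>^k\partial^\alpha f\in L^2\text{ for }|\alpha|\le k\}$.
\end{itemize}

\section{Singular integrals attached to the level surface}\label{sec2}
In this section $\rho=Q^{1/\deg Q}$ with $Q$ as in \eqref{homo}, and $\Sigma=\{\rho=1\}$. We define $K$, $p_K$, $p_\Sigma$ as before and extend $K$ homogeneously of degree zero. For $\xi=r\omega$ with $\omega\in\Sigma$ we have $d\xi=r^ddr\,d\mu(\omega)$, where $d\mu=dS/|\nabla\rho|$.

Error terms will be controlled by the kernel
\begin{equation}\label{hardy}
\mathcal H(x,y)=\sum_{j\ge k}2^{kn}\<2^jx\>^{-2n}\<2^ky\>^{-2n},\qquad j,k\in\Z .
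\end{equation}
It is $O(|x|^{-n})$ for $|y|\le|x|$ and $O(|y|^{-n}\log(2|y|/|x|))$ for $|y|\ge|x|$. The second bound defines a bounded operator on $L^1$, and $|x|^{-n}\in L^{1,\infty}$, so $\mathcal H$ is of weak type $(1,1)$. Schur's test with powers of $|x|$ shows that it is bounded on $L^p$ for $1<p<\infty$.

\subsection{Half-waves}
For $b\in C_0^\infty(\R^n\setminus0)$ and $s\ge0$ put
\[
u_b(s,x)=\int e^{i(x\cdot\xi-s\rho(\xi))}b(\xi)\,d\xi .
\]
Constants will depend on an annulus containing $\supp b$ and on finitely many derivatives of $b$. Unless $|x|\sim s$, we have $|u_b|\lesssim(1+s+|x|)^{-N}$. Also
\begin{equation}\label{conv}
u_{b'b}(s)=b'(D)u_b(s),\qquad u_{b(\cdot/\lambda)}(s,x)=\lambda^nu_b(\lambda s,\lambda x),
\end{equation}
so $L^q$ estimates need only be proved for $b=\beta(\rho)$. Without any curvature assumption, $\|u_b(s)\|_1\lesssim\<s\>^{d/2}$ by \cite{SSS}.

\begin{lemma}\label{lem-conc}
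Let $b=\beta(\rho)$ and fix $N$. For each $x$ there is a nonempty set $Z_x\subset\R$ with at most $C_N$ points such that $|u_b(s,x)|\le C_N\<\dist(s,Z_x)\>^{-N}$.
\end{lemma}

\begin{proof}
Let $f_x(\tau)=\mu\{\omega:x\cdot\omega\le\tau\}$ and $\psi(\tau)=\int e^{-ir\tau}\beta(r)r^ddr$. Then $u_b(s,x)=\int\psi'(s-\tau)f_x(\tau)d\tau$, and all moments of $\psi'\in\mathcal S$ vanish. Now
\[
f_x(\tau)=n\,\big|\{\xi:\rho(\xi)\le1,\ x\cdot\xi\le\tau\rho(\xi)\}\big|,
\]
and the volume of a semialgebraic family of bounded sets is a function of the parameters definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{CLR}. By cell decomposition \cite[\S4]{DM}, there are sets $Z_x$ of bounded cardinality such that, on each complementary interval, $f_x\in C^{N+1}$ and each of $f_x',\dots,f_x^{(N+1)}$ has constant sign. With $\ell=\frac12\dist(\tau,Z_x)$, monotonicity gives
\[
\ell\,|f_x^{(j)}(\tau)|\le2\sup_{|\tau'-\tau|\le\ell}|f_x^{(j-1)}(\tau')|,\qquad 1\le j\le N.
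\]
Hence $|f_x^{(j)}(\tau)|\lesssim\dist(\tau,Z_x)^{-j}$. Subtracting from $f_x$ its Taylor polynomial of degree $N-1$ at $s$ proves the lemma.
\end{proof}

The map $\mathcal G(\tau,\omega)=\tau\nabla\rho(\omega)$ on $(0,\infty)\times\Sigma$ has Jacobian $\sim\tau^d|K(\omega)|$. It is semialgebraic, so each $x$ has $O(1)$ preimages with $K(\omega)\neq0$. Let $\sum_{\mathcal G=x}$ denote the sum over these preimages. By the area formula,
\begin{equation}\label{area}
\int\Big|\sum_{\mathcal G=x}\phi(\tau,\omega)\Big|^qdx\lesssim\iint|\phi|^q\,\tau^d|K|\,d\tau\,d\mu .
\end{equation}

Let $R\ge1$. For a function $u$ on $[R,2R]\times\R^n$, let $[u]_q$ be the larger of $\sup_s\|u(s)\|_q$ and the $L^q\to L^q$ norm of $g\mapsto\int_R^{2R}u(s,\cdot)g(s)ds$. Take $\theta\in C_0^\infty(\R)$ equal to $1$ near $0$ and a small $\delta=\delta(n)>0$. Split $u_b=u^\sharp+u^\flat$, where $u^\flat$ has the amplitude $b\,\theta(R^\delta K)$.

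\begin{lemma}\label{lem-split}
{\rm(i)} For $R\le s\le2R$,
\begin{equation}\label{good}
|u^\sharp(s,x)|\lesssim\sum_{\mathcal G=x,\ \tau\sim R}R^{-d/2}|K(\omega)|^{-1/2}\<s-\tau\>^{-2}+(R+|x|)^{-2n}.
\end{equation}

{\rm(ii)} Let $2<q_1<p_K$, and suppose that $(D_{q_1})$ holds up to a factor $s^\ep$ for every $\ep$. If $1<q<q_1$, then $[u^\flat]_q\lesssim R^{\gamma_q-c}$ for some $c=c(q)>0$. Moreover $p_\Sigma\ge q_1$.

{\rm(iii)} We have $p_\Sigma>2$, and $(D_q)$ implies $q<p_K$. If $K$ has no zeros, then $p_\Sigma=\infty$.
\end{lemma}

\begin{proof}
(i) We may assume $|x|\sim R\gg1$. Cut the part of $\Sigma$ where $|K|\gtrsim R^{-\delta}$ into patches of diameter $R^{-2\delta}$, and consider the phase $\omega\mapsto x\cdot\omega/|x|$. By the inverse function theorem, on each patch either its gradient is $\gtrsim R^{-3\delta}$, or it has exactly one critical point in the doubled patch, where the inverse Hessian is $O(R^\delta)$. So all constants in a stationary phase expansion of fixed length are $O(R^{C\delta})$. For small $\delta$ this gives
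\[
\int_\Sigma e^{irx\cdot\omega}b(r\omega)\big(1-\theta(R^\delta K)\big)d\mu=\sum_{\omega\ \rm critical}e^{irx\cdot\omega}A_\omega(r)+O(R^{-2n}),
\]
where $A_\omega\in C_0^\infty$ and $|\partial_r^jA_\omega|\lesssim R^{-d/2}|K(\omega)|^{-1/2}$. At a critical point $x=\pm\tau\nabla\rho(\omega)$ with $\tau\sim R$, and then $x\cdot\omega=\pm\tau$. Integration by parts in $r$ yields \eqref{good}.

(ii) By \eqref{good} and \eqref{area}, $[u^\sharp]_q\lesssim R^{\gamma_q}$ for $1\le q<p_K$. Hence $[u^\flat]_1\lesssim R^{\gamma_1}$. Plancherel's theorem and $p_K>2$ give
\begin{equation}\label{L2gain}
[u^\flat]_2\lesssim\mu\{|K|\lesssim R^{-\delta}\}^{1/2}\lesssim R^{-c}.
\end{equation}
If $b=\beta(\rho)$, then by Lemma \ref{lem-conc} we have $u_b(s,x)=O(R^{-N})$ outside a set of $s$ of measure $O(R^\ep)$. H\"older's inequality gives
\[
\Big|\int_R^{2R}u_b\,g\,ds\Big|^{q_1}\lesssim R^{\ep q_1}\int_R^{2R}|u_b|^{q_1}|g|^{q_1}ds+R^{-N}\|g\|_{q_1}^{q_1}.
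\]
Integrating over $|x|\lesssim R$, we get $[u_b]_{q_1}\lesssim R^{\gamma_{q_1}+2\ep}$. By \eqref{conv} this holds for all $b$, and hence also for $u^\flat$. Interpolation with \eqref{L2gain} proves the bound for $u^\flat$. Adding $u^\sharp$ gives $(D_q)$ for $2\le q<q_1$.

(iii) Interpolating \eqref{L2gain} with $|u^\flat|\lesssim1$ gives $(D_q)$ for $q$ near $2$. If $K$ has no zeros, then $u^\flat=0$ for large $R$, so $p_\Sigma=\infty$.

Now assume $(D_q)$. Let $b=\beta(\rho)\not\equiv0$ and $b'(r\omega)=\beta(r)\alpha(\omega)$, where $0\le\alpha\in C_0^\infty(\{K\ne0\})$. Then $\<u_b(s),u_{b'}(s)\>=c\int\alpha\,d\mu$ with $c>0$. By stationary phase and \eqref{area},
\[
\limsup_{s\to\infty}s^{-\gamma_{q'}}\|u_{b'}(s)\|_{q'}\le C\big\|\alpha|K|^{\frac12-\frac1q}\big\|_{L^{q'}(\mu)},
\]
with $C$ independent of $\alpha$. Thus $\int\alpha\,d\mu\lesssim\|\alpha|K|^{\frac12-\frac1q}\|_{q'}$, and by duality $|K|^{\frac1q-\frac12}\in L^q(\mu)$.
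\end{proof}

The next result is proved in the appendix.

\begin{proposition}\label{prop-exp}
If $n\le3$, or if $\{\rho\le1\}$ is convex, then $p_\Sigma=p_K$.
\end{proposition}

\subsection{Two model operators}
Let $h(x)=\max_{\omega\in\Sigma}x\cdot\omega$. If $K$ has no zeros, then $\Sigma$ is strictly convex, and $\nabla\rho$ is a diffeomorphism from $\Sigma$ onto $\{h=1\}$.

\begin{proposition}\label{prop-model}
Let $a_k(\xi,\eta)$ be finitely many smooth functions, indexed by integers $k$ and supported in a fixed compact subset of $(\R^n\setminus0)^2$. Let $T_k$ have the Fourier kernel
\[
\frac{2^{-kd}\,a_k(2^{-k}\xi,2^{-k}\eta)}{\rho(\xi)-\rho(\eta)-i0}.
\]
If $p^*<p_\Sigma$, then $\|\sum_kT_k\|_{L^p\to L^p}\lesssim\sup_k\|a_k\|_{C^N}$ for some $N$. If $K$ has no zeros, the same bound holds from $L^1$ to $L^{1,\infty}$.
\end{proposition}

\begin{proof}
Expand $a_k$ in Fourier series in the radial variables and in spherical harmonics in the angular ones. The coefficients decay rapidly, uniformly in $k$, so the series can be summed in $L^p$ and in $L^{1,\infty}$. We may therefore assume $a_k=c_kb(\xi)\overline{b'(\eta)}$, where $|c_k|\le1$ and $b,b'$ have the form $\beta(r)\alpha(\omega)$. Since
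\begin{equation}\label{laplace}
(z-i0)^{-1}=i\int_0^\infty e^{-isz}ds,
\end{equation}
the integral kernel of $T_k$ is a constant times $c_k2^{kn}\kappa(2^kx,2^ky)$, where
\[
\kappa(x,y)=\int_0^\infty u_b(s,x)\overline{u_{b'}(s,y)}\,ds .
\]

\underline{\it The $L^p$ estimate.} The part $s\le1$ is dominated, after summation in $k$, by $\mathcal H$. The rest of $T_k$ is a constant times $c_kS_k(S_k')^*$, where
\[
S_kg(x)=2^{k(n+1)/2}\int_{2^{-k}}^\infty u_b(2^ks,2^kx)g(s)\,ds
\]
and $S'_k$ is defined with $b'$. We claim that
\begin{equation}\label{vector}
\|(S_kg_k)_k\|_{L^q(\R^n;\ell^2)}\lesssim\|(s^{\gamma_q}g_k)_k\|_{L^q(\R_+;\ell^2)},\qquad1<q<p_\Sigma .
\end{equation}
On each interval $2^ks\in[R,2R]$, $R=2^l\ge1$, split $u_b$ into three terms. The first is bounded by the sum in \eqref{good}, the second is $u^\flat1_{|x|\sim R}$, and the third is $O((R+|x|)^{-2n})$.

The first terms together contribute at most
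\[
C\sum_{\mathcal G=x}\tau^{-d/q}|K(\omega)|^{-1/2}\,\mathbb M(s^{\gamma_q}g_k)(\tau),
\]
where $\mathbb M$ is the Hardy--Littlewood maximal operator. As $q<p_K$, they satisfy \eqref{vector} by \eqref{area} and the Fefferman--Stein inequality.

For fixed $l$, the second term maps functions on $s\sim2^{l-k}$ to functions on $|x|\sim2^{l-k}$. By scaling and Lemma \ref{lem-split}, its norm from $L^q(s^{q\gamma_q}ds)$ to $L^q$ is $O(2^{-cl})$. These sets have bounded overlap in $k$, so the vector-valued norm is also $O(2^{-cl})$, and we can sum in $l$.

The third terms are dominated by the kernel $s^{-(n+1)/2}(1+|x|/s)^{-2n}$. This kernel is positive, homogeneous and independent of $k$. It satisfies \eqref{vector} by Schur's test, since $\int_0^\infty s^{-1-n/q}(1+1/s)^{-2n}ds<\infty$. This proves the claim.

By \eqref{vector} with $q=p$ and its dual with $q=p'$, the family $S_k(S_k')^*$ is bounded on $L^p(\ell^2)$. These operators are localized to $|\xi|\sim|\eta|\sim2^k$, so the Littlewood--Paley theorem gives the $L^p$ estimate.

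\underline{\it The weak estimate.} Let $K$ have no zeros. For $h(x)\gtrsim1$, stationary phase gives
\[
u_b(s,x)=h(x)^{-d/2}\tilde\alpha(x)\psi(s-h(x))+O\big(h(x)^{-d/2-1}\<s-h(x)\>^{-N}\big),
\]
with $\tilde\alpha$ bounded and $\hat\psi\in C_0^\infty(\R\setminus0)$. Suppose first that $h(x)$ and $h(y)$ do not lie in equal or adjacent dyadic intervals. Then $|\kappa|\lesssim\<x\>^{-N}\<y\>^{-N}$, and the sum over $k$ is dominated by $\mathcal H$. Otherwise, with $r=h(x)$ and $r'=h(y)$,
\[
\kappa(x,y)=(rr')^{-d/2}\tilde\alpha(x)\overline{\tilde\alpha'(y)}\,\Psi(r-r')+O\big(\min\{r^{-d},r^{-n}\}\<r-r'\>^{-N}\big),
\]
where $\hat\Psi\in C_0^\infty(\R\setminus0)$. The dilates of the error sum to $O(r^{-n}\log(2+r/|r-r'|))$, which is bounded on $L^1$ in the region $r\sim r'$. The main terms sum to a convolution in $r$ with the Mikhlin multiplier $\sum_kc_k\hat\Psi(2^{-k}\cdot)$, applied to $r^{-d/2}\int\delta(h(y)-r)\overline{\tilde\alpha'(y)}f(y)dy$. Use the one-dimensional weak $(1,1)$ estimate on each dyadic annulus, and add the results.
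\end{proof}

\begin{proposition}\label{prop-high}
Let $\lambda\gg1$. Suppose that $a(\zeta,\eta)$ is supported where $\rho(\eta)\sim\rho(\eta+\zeta)\sim\lambda$, and that
\begin{equation}\label{symb}
|\partial_\zeta^\alpha\partial_\eta^\beta a|\lesssim\<\zeta\>^{-N}\lambda^{-|\beta|}\qquad\text{for all }\alpha,\beta,N.
\end{equation}
Let $Z$ have the Fourier kernel $a(\xi-\eta,\eta)/(\rho(\xi)-\rho(\eta)-i0)$. Then $\|Z\|_{L^2\to L^2}\lesssim1$, and $\|Z\|_{L^p\to L^p}\lesssim\lambda^d$ for $p^*<p_\Sigma$. If $K$ has no zeros, then $\|Z\|_{L^p\to L^p}\lesssim\lambda$ for $p=1,\infty$.
\end{proposition}

\begin{proof}
By \eqref{laplace}, $Z=i\int_0^\infty e^{-is\rho(D)}Ae^{is\rho(D)}ds$, where $A$ has the Fourier kernel $a(\xi-\eta,\eta)$. Schur's test shows that $\<x\>A\<x\>$ is bounded on $L^2$. The trace inequality $\|\hat g\|_{L^2(r\Sigma)}\lesssim\|\<x\>g\|_2$ holds uniformly in $r$, and gives $\int\|\<x\>^{-1}e^{is\rho(D)}f\|_2^2ds\lesssim\|f\|_2^2$. This proves the $L^2$ bound.

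Next, write $a(\xi-\eta,\eta)=\beta(\rho(\xi)/\lambda)\int e^{-iz\cdot(\xi-\eta)}\tilde a(z,\eta)dz$ with a suitable cutoff $\beta$. Then $|\partial_\eta^\gamma\tilde a|\lesssim\<z\>^{-N}\lambda^{-|\gamma|}$. The exponential only conjugates the operator by a translation, so Proposition \ref{prop-model} gives the bound $\lambda^d$.

Now let $K$ have no zeros. We split the $s$-integral at $s=\lambda$.

\underline{\it Case $s\le\lambda$.} Let $r_2=\rho(\eta+\zeta)-\rho(\eta)-\zeta\cdot\nabla\rho(\eta)$. On $\supp a$ we have $|\partial_\zeta^\alpha\partial_\eta^\beta r_2|\lesssim\<\zeta\>^2\lambda^{-1-|\beta|}$, so $ae^{-isr_2}$ satisfies \eqref{symb}. The operator $e^{-is\rho(D)}Ae^{is\rho(D)}$ has the symbol
\[
\sigma_s(x,\eta)=\int e^{i\zeta\cdot(x-s\nabla\rho(\eta))}ae^{-isr_2}d\zeta,\qquad|\partial_\eta^\beta\sigma_s|\lesssim(\<s\>/\lambda)^{|\beta|}\<x-s\nabla\rho(\eta)\>^{-N}.
\]
Since $\nabla\rho:\Sigma\to\{h=1\}$ is a diffeomorphism, its integral kernel is bounded by
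\[
C\lambda^n\<s\>^{-d}\<h(x)-s\>^{-2}\big\langle\lambda(x-y)/\<s\>\big\rangle^{-N}.
\]
As $\lambda\gtrsim\<s\>$, we may replace $h(x)$ by $h(y)$ here. Both Schur norms of this part are thus at most $C\sup_\tau\int_0^\lambda\<s\>\<\tau-s\>^{-2}ds\lesssim\lambda$.

\underline{\it Case $s\ge\lambda$.} Use a partition into unit cubes and Fourier series on each cube. Then $a(\xi-\eta,\eta)$ is a sum of terms $e^{-iz\cdot\xi+iz'\cdot\eta}\phi(\xi-\nu)\phi(\eta-\nu')$, where $\phi\in C_0^\infty$ is real, $\nu,\nu'\in\Z^n$ have size $\sim\lambda$, and $z,z'$ lie in a lattice. The coefficients decay rapidly in $z$, $z'$ and $\nu-\nu'$. Put $u_\nu=u_{\phi(\cdot-\nu)}$ and $L=s/\lambda\ge1$. We claim that
\begin{equation}\label{packet}
|u_\nu(s,x)|\lesssim L^{-d/2}\<h(x)-s\>^{-N}\big\langle(x-s\nabla\rho(\nu))/L\big\rangle^{-N}.
\end{equation}
If $|x-s\nabla\rho(\nu)|\gg L$, integration by parts gives the stronger bound $|x-s\nabla\rho(\nu)|^{-N}$. Otherwise the maximizer $\omega_x$ of $x\cdot\omega$ is within $O(1/\lambda)$ of $\nu/\rho(\nu)$. Write $\xi=r\omega$, and let $w/\lambda$ be coordinates on $\Sigma$ centered at $\omega_x$. In $(r-\rho(\nu),w)$ the amplitude, including the Jacobian, is a uniformly smooth bump function. The phase is $r(h(x)-s)-L(r/\lambda)q(w)$, where $q$ has a uniformly nondegenerate minimum $q(0)=0$. Stationary phase in $w$ and integration by parts in $r$ give \eqref{packet}.

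By \eqref{packet}, $\|u_\nu(s)\|_1\lesssim L^{d/2}$. Moreover
\[
\sum_{|\nu|\sim\lambda}L^{d/2}|u_\nu(s,y)|\lesssim\lambda\<h(y)-s\>^{-2},
\]
because $\nabla\rho(\nu)$ lies in a given ball of radius $1/\lambda$ for only $O(\lambda)$ of these $\nu$. Integrating in $s$, we find that both Schur norms are again $O(\lambda)$.
\end{proof}

\section{Stationary formula and the amplitude at high and low energy}
Complex conjugation turns $W_+$ for $P(\xi)$ into $W_-$ for $P(-\xi)$. All our statements are invariant under this reflection, so from now on we consider only $W_-$. Let $R_0^+(E)=(H_0-E-i0)^{-1}$.

\subsection{The stationary formula}
We remove embedded eigenvalues by adding a multiple of the eigenprojection, a device familiar from \cite{AHS}.

\begin{lemma}\label{lem-stat}
There is a smooth map $\eta\mapsto\Phi_\eta\in\mathcal S$ on $\{P>E_0\}$ such that, on functions with $\hat f\in C_0^\infty(\{P>E_0\})$, the operator $I-W_-$ has the Fourier kernel
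\begin{equation}\label{stat}
\frac{t(\xi,\eta)}{P(\xi)-P(\eta)-i0},\qquad t(\xi,\eta)=(2\pi)^{-n}\<\Phi_\eta,e_\xi\>.
\end{equation}
If $1+VR_0^+(P(\eta))$ is invertible on some $X_k$, $k\ge2$, then $\Phi_\eta=(1+VR_0^+(P(\eta)))^{-1}Ve_\eta$.
\end{lemma}

\begin{proof}
Let $\mathcal I\subset(E_0,\infty)$ be a compact interval. By \cite{Ag} or \cite[\S14.5]{Ho}, the eigenvalues of $H$ in $\mathcal I$ have finite total multiplicity, and the eigenfunctions decay rapidly. By ellipticity they lie in $\mathcal S$. Let $\Pi$ be the projection onto their span. Put $\tilde V=V+c\Pi$, with $c$ so large that $\tilde H=H_0+\tilde V$ has no eigenvalue in $\mathcal I$. We have $e^{it\tilde H}-e^{itH}=(e^{ict}-1)e^{itH}\Pi$, and $\Pi e^{-itH_0}\to0$ strongly. Hence $H$ and $\tilde H$ have the same wave operators.

By the limiting absorption principle, $\tilde VR_0^+(E)$ maps $X_k$ into $X_{k+m}$, so it is compact on $X_k$. It is of class $C^{k-2}$ in $E$. Suppose that $\Phi=-\tilde VR_0^+(E)\Phi$ with $E\in\mathcal I$. Then $\Phi\in\mathcal S$, and $\<R_0^+(E)\Phi,\Phi\>$ is real, so $\hat\Phi$ vanishes on $\{P=E\}$. Thus $R_0^+(E)\Phi\in\mathcal S$ is annihilated by $\tilde H-E$, and therefore $\Phi=0$.

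It follows that $\Phi_\eta=(1+\tilde VR_0^+(P(\eta)))^{-1}\tilde Ve_\eta$ is well defined and smooth with values in $\mathcal S$. Finally, the Abel limit
\[
W_-f=f-\lim_{\ep\downarrow0}(2\pi)^{-n/2}\int(\tilde H-P(\eta)-i\ep)^{-1}\tilde Ve_\eta\,\hat f(\eta)\,d\eta
\]
and the resolvent identity give \eqref{stat}. The same computation works with $V$ wherever $1+VR_0^+$ is invertible. Since $W_-$ determines $t$, all these local definitions agree.
\end{proof}

\begin{lemma}\label{lem-high}
For large $|\eta|$ and all $\alpha,\beta,N$,
\[
\big|\partial_\zeta^\alpha\partial_\eta^\beta\big(t(\eta+\zeta,\eta)-(2\pi)^{-n/2}\hat V(\zeta)\big)\big|\lesssim\<\zeta\>^{-N}|\eta|^{1-m-|\beta|}.
\]
\end{lemma}

\begin{proof}
Let $\lambda=|\eta|$ and $E=P(\eta)$. For $k\ge j+2$ we have
\[
\|\<x\>^{-k}\partial_E^jR_0^+(E)\<x\>^{-k}\|_{L^2\to L^2}\lesssim\lambda^{(j+1)(1-m)}.
\]
This is clear at frequencies $|\xi|\not\sim\lambda$. At frequencies $|\xi|\sim\lambda$ it follows from \eqref{laplace}, because integration by parts bounds the weighted norm of $e^{-isH_0}$ by $C\<\lambda^{m-1}s\>^{-k}$.

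The operator $G_\eta=e_{-\eta}R_0^+(E)e_\eta=(P(D+\eta)-P(\eta)-i0)^{-1}$ commutes with $\partial_x$. The differential operator $\partial_\eta^\beta(P(D+\eta)-P(\eta))$ has coefficients $O(\lambda^{m-1-|\beta|})$. Hence, for $k\ge2$ and a suitable $k'=k'(k,\beta)$,
\[
\|VG_\eta\|_{X_k\to X_k}\lesssim\lambda^{1-m},\qquad\|V\partial_\eta^\beta G_\eta\|_{X_{k'}\to X_k}\lesssim\lambda^{1-m-|\beta|}.
\]
Now $e_{-\eta}\Phi_\eta=(1+VG_\eta)^{-1}V$. Differentiating this formula gives $\|\partial_\eta^\beta(e_{-\eta}\Phi_\eta-V)\|_{X_k}\lesssim\lambda^{1-m-|\beta|}$ for $\lambda\ge\lambda(k,\beta)$. The remaining compact range of $\eta$ is covered by Lemma \ref{lem-stat}.
\end{proof}

\subsection{The amplitude near zero}
We use projections defined by vanishing moments, as in \cite{JN,MWY,CSWY}. No explicit resolvent kernel is available here, so we compute in Fourier variables.

\begin{lemma}\label{lem-low}
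Let $P=\rho^m$ be homogeneous, and let zero be a regular point of $H$. For small $\eta\ne0$,
\begin{align}
|\partial_\xi^\alpha\partial_\eta^\beta t(\xi,\eta)|&\lesssim|\eta|^{-|\beta|}(|\xi|+|\eta|)^{m-n-|\alpha|},&&|\xi|\lesssim1,\label{low1}\\
|\partial_\xi^\alpha\partial_\eta^\beta t(\xi,\eta)|&\lesssim|\eta|^{-|\beta|}\big|\log|\eta|\big|\,\<\xi\>^{-N},&&\xi\in\R^n.\label{low2}
\end{align}
\end{lemma}

\begin{proof}
Write $V=Uv^2$, where $v=|V|^{1/2}$, $U=1$ on $\{V\ge0\}$ and $U=-1$ elsewhere. Let $M(\lambda)=U+vR_0^+(\lambda^m)v$. Put $k_0=(m-n)/2$, and let $J$ be the least nonnegative integer greater than $k_0$. Let
\[
Y_j=\Big\{f\in L^2:\int x^\alpha vf=0\text{ for }|\alpha|<j\Big\}.
\]
Let $\Pi_J$ be the projection onto $Y_J$, and for $j<J$ let $\Pi_j$ be the projection onto $Y_j\ominus Y_{j+1}$. Define
\[
\Lambda=\sum_{0\le j<k_0}\lambda^{k_0-j}\Pi_j+|\log\lambda|^{-1/2}\Pi_{k_0}+\Pi_J,
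\]
where the middle term is present only if $k_0$ is a nonnegative integer.

\underline{\it Step 1: the limit of $\Lambda M\Lambda$.} If $f\in\Pi_iL^2$, then $\widehat{vf}$ is smooth and vanishes to order $i$ at $0$. So for $g\in\Pi_jL^2$, up to a term that is smooth at $\lambda=0$,
\[
\<vR_0^+(\lambda^m)vf,g\>=\int_0^\infty\frac{r^{\sigma+m-1}G(r)}{r^m-\lambda^m-i0}\,dr,\qquad\sigma=i+j-2k_0 .
\]
Here $G$ is smooth on $[0,\infty)$ and supported in $[0,1]$, with seminorms $O(\|f\|\|g\|)$. As $\lambda\to0$, the integral converges if $\sigma>0$, and it equals $G(0)|\log\lambda|+O(1)$ if $\sigma=0$. If $\sigma<0$, it equals
\[
\lambda^\sigma\Big(G(0)e^{-i\pi\sigma/m}\int_0^\infty\frac{r^{\sigma+m-1}}{r^m+1}dr+o(1)\Big).
\]
Applying $\lambda\partial_\lambda$ replaces $G$ by $\sigma G+rG'$. Therefore
\begin{equation}\label{Mder}
\|\Lambda\,((\lambda\partial_\lambda)^lM)\,\Lambda\|\lesssim1,\qquad l\ge0,
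\end{equation}
and $\Lambda M\Lambda$ converges in norm. The limit is block diagonal with respect to the three terms of $\Lambda$.

\underline{\it Step 2: the limit is invertible.} For $f$ in the first block, let $\pi_f$ be the sum over $j<k_0$ of the degree $j$ Taylor terms of $\widehat{v\Pi_jf}$ at $0$. The map $f\mapsto\pi_f$ is injective, so the form $\int\pi_f\overline{\pi_g}(P+1)^{-1}d\xi$ defines a positive definite matrix $\Gamma$. The first block is $\Theta\Gamma\Theta$ with $\Theta=\sum e^{i\pi(k_0-j)/m}\Pi_j$, and so it is invertible. The second block is the Gram matrix in $L^2(\mu)$ of the Taylor terms of degree $k_0$. It is also positive definite.

The third block is the operator on $Y_J$ with the form $\<Uf,g\>+\int\widehat{vf}\,\overline{\widehat{vg}}\,P^{-1}d\xi$. The second term is compact and $Y_J$ has finite codimension, so this operator is self-adjoint and Fredholm. If $V\ge0$, it is $\ge1$. In general, let $f$ be in its kernel, and put
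\[
\psi_0(x)=(2\pi)^{-n/2}\int\Big(e^{ix\cdot\xi}-1_{|\xi|<1}\sum_{j<J}\frac{(ix\cdot\xi)^j}{j!}\Big)\frac{\widehat{vf}(\xi)}{P(\xi)}\,d\xi .
\]
Then $P(D)\psi_0=vf$, and the part $|\xi|\ge1$ lies in $L^2$. If $k_0\ge0$, the bracket is $O(|x|^{k_0}|\xi|^{k_0})$ for $|\xi|<1$, and $k_0+J-m>-n$. So the part $|\xi|<1$ is $O(|x|^{k_0})$. If $k_0<0$, then $\psi_0\in\dot H^{m/2}\subset|x|^{m/2}L^2$ by Hardy's inequality. In both cases $\psi_0\in\<x\>^sL^2$ for all $s>m/2$.

The equation for $f$ says that $Uf+v\psi_0\perp Y_J$. That is, $Uf+v\psi_0=vq$ for a polynomial $q$ of degree less than $J$. Then $\psi=q-\psi_0$ lies in the same weighted spaces, and satisfies $v\psi=Uf$ and $H\psi=0$. Since zero is regular, $\psi=0$, and so $f=0$.

\underline{\it Step 3: the bounds.} By Step 2 and \eqref{Mder}, $M(\lambda)$ is invertible for small $\lambda$, and $(\lambda\partial_\lambda)^lM^{-1}=\Lambda\,O(1)\,\Lambda$. With $\lambda=\rho(\eta)$, Lemma \ref{lem-stat} gives $\Phi_\eta=vM(\lambda)^{-1}ve_\eta$. The function $\xi\mapsto\Pi_j(ve_\xi)$ vanishes to order $j$ at $0$, so
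\[
\|\Lambda\,\partial_\xi^\alpha(ve_\xi)\|\lesssim(\lambda+|\xi|)^{\max(k_0,0)-|\alpha|},\qquad|\xi|\lesssim1.
\]
This proves \eqref{low1}, and also $\|\partial_\eta^\beta\Phi_\eta\|_2\lesssim\lambda^{-|\beta|}$. Next, take $\theta\in C_0^\infty(\R^n)$ equal to $1$ near $0$, and write
\[
\Phi_\eta=Ve_\eta-V\int\frac{e_\xi\,\theta(\xi)t(\xi,\eta)}{P(\xi)-\lambda^m-i0}d\xi-V(1-\theta(D))R_0^+(\lambda^m)\Phi_\eta .
\]
By \eqref{low1} and the substitution $\xi\to\lambda\xi$, the derivatives $\partial_x^\alpha\partial_\eta^\beta$ of the integral are $O(\<x\>^{|\beta|+1}\lambda^{-|\beta|}|\log\lambda|)$. The last operator gains $m$ derivatives, uniformly in $\lambda$. Induction gives $\|\partial_\eta^\beta\Phi_\eta\|_{X_k}\lesssim\lambda^{-|\beta|}|\log\lambda|$ for every $k$, which is \eqref{low2}.
\end{proof}

\section{The proof of the boundedness}\label{sec4}

\begin{proposition}\label{prop-WH}
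Let $P$ be homothetic. Then $W_-^H$ satisfies the bounds in Theorem \ref{thm3} {\rm(i)} and {\rm(ii)}, with $\Sigma=\{Q=1\}$. If $p^*<p_\Sigma$, then $W_-\chi_1(H_0)\in\B(L^p)$ for every $\chi_1\in C_0^\infty(E_0,\infty)$.
\end{proposition}

\begin{proof}
Conjugating by $e_{\xi_0}$, we may assume $\xi_0=0$, so that $P$ is a polynomial in $\rho$. This polynomial takes each value $E>E_0$ at exactly one $\rho>0$, with positive derivative there. Hence
\begin{equation}\label{quot}
\frac{\rho(\xi)-\rho(\eta)}{P(\xi)-P(\eta)}
\end{equation}
is smooth and positive for $P(\eta)>E_0$ and $\xi\ne0$. It is a symbol of order $1-m$ where $\rho(\xi)\sim\rho(\eta)\gg1$.

The multiplier $\chi(H_0)$ is bounded on every $L^p$, so we need only consider the kernel \eqref{stat} times $\chi(P(\eta))$. Decompose it dyadically in $\rho(\xi)$ and $\rho(\eta)$. By Lemmas \ref{lem-stat} and \ref{lem-high}, the part with $\rho(\xi)\not\sim\rho(\eta)$ is a Schwartz function. Each piece with $\rho(\xi)\sim\rho(\eta)\sim\lambda=2^k$ is covered by Proposition \ref{prop-model}, which proves the last assertion.

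For large $k$, this piece is $\lambda^{1-m}Z$ with $Z$ as in Proposition \ref{prop-high}. Under the condition in (ii), we can write $\frac12-\frac1{p^*}=\vartheta(\frac12-\frac1q)$ with $2<q<p_\Sigma$ and $0\le\vartheta<\min\{1,(m-1)/d\}$. By interpolation the piece has norm $O(\lambda^{1-m+d\vartheta})$, which is summable in $k$. If $K$ has no zeros, its norm is $O(\lambda^{1-m+|1-2/p|})$. This is summable for $1<p<\infty$, and also for $p=1$ if $m\ge4$.
\end{proof}

Since $p_\Sigma>2$, this proves the sufficiency in Theorem \ref{thm1}.

\begin{proof}[Proof of Theorem \ref{thm3} {\rm(i)} and {\rm(ii)}]
Here $E_0=0$. Choose $\chi$ so that Lemma \ref{lem-low} applies on the support of $1-\chi(P)$. By Proposition \ref{prop-WH}, it remains to bound the kernel \eqref{stat} times $1-\chi(P(\eta))$. Decompose it into pieces with $\rho(\eta)\sim2^k$, $k<0$. The partial sums converge strongly on $L^2$, so uniform bounds for finite sums suffice. We distinguish three regions.

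(I) $\rho(\xi)\sim2^k$. By \eqref{low1}, the product of $t$ with \eqref{quot} and the cutoffs equals $2^{-kd}a_k(2^{-k}\xi,2^{-k}\eta)$, where the $a_k$ are bounded in every $C^N$. Proposition \ref{prop-model} applies.

(II) $\rho(\xi)\ll2^k$, or $\rho(\xi)\sim2^j$ with $2^k\ll2^j\lesssim1$. Put $j=k$ in the first case. The denominator has size $2^{jm}$. By \eqref{low1} and integration by parts, the integral kernel is $O(2^{kn}\<2^jx\>^{-N}\<2^ky\>^{-N})$. So the sum is dominated by $\mathcal H$.

(III) $\rho(\xi)\gtrsim1$. By \eqref{low2}, the integral kernel is $O(|k|2^{kn}\<x\>^{-N}\<2^ky\>^{-N})$. Its $L^p$ operator norm is $O(|k|2^{kn/p})$, which is summable for $1\le p<\infty$.

Thus the low energy part is bounded for $p^*<p_\Sigma$, and it is of weak type $(1,1)$ if $K$ has no zeros.
\end{proof}

\section{The proof of the unboundedness}
\subsection{The curvature obstruction}

\begin{proof}[Proof of Theorem \ref{thm3} {\rm(iii)}]
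By Lemma \ref{lem-split} (iii), it suffices to prove $(D_{p^*})$. The operator $I-W_-^*$ also has a Fourier kernel of the form \eqref{stat}, with the amplitude $-\overline{t(\eta,\xi)}$. So we may assume $p>2$.

By Lemma \ref{lem-high}, $t(\xi_1,\xi_1)\neq0$ for every large $\xi_1$. Choose $\eta_1$ close to $\xi_1$ with $\rho(\eta_1)=\rho(\xi_1)$ and $K(\eta_1)\ne0$. Let $b\ge0$ be a bump function with $b(\eta_1)>0$ and very small support. Stationary phase gives $\|u_b(s)\|_p\lesssim s^{\gamma_p}$. Let $\beta\in C_0^\infty(\R^n\setminus0)$ with $\beta(\xi_1)=1$. By \eqref{laplace},
\begin{equation}\label{delta}
\frac{e^{isz}}{z-i0}=2\pi i\,\delta(z)-i\int_{-\infty}^{-s}e^{-i\tau z}d\tau .
\end{equation}
Use this with $z=\rho(\xi)-\rho(\eta)$, and integrate by parts in $\rho(\eta)$ in the last term. We obtain $\beta(D)(I-W_-)u_b(s)=u_{b_1}(s)+O(s^{-N})$ in $\mathcal S$, where
\[
b_1(\xi)=2\pi i\,\beta(\xi)\int\delta(P(\xi)-P(\eta))\,t(\xi,\eta)b(\eta)\,d\eta .
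\]
Thus $\|u_{b_1}(s)\|_p\lesssim s^{\gamma_p}$, and $b_1(\xi_1)\neq0$. By \eqref{conv}, the same decay holds for every amplitude supported near $\xi_1$. A partition of unity and scaling give $(D_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The degree $m$ is even. If $m=2$, then $\Sigma$ is an ellipsoid and Theorem \ref{thm3} (i) applies. Otherwise $n\le m$, and $p_\Sigma=p_K$ by Proposition \ref{prop-exp}. Parts (ii) and (iii) then show that $W_\pm\in\B(L^p)$ exactly when $p^*<p_K$.
\end{proof}

\subsection{The Besicovitch obstruction}
Let $P$ be arbitrary again, and put
\[
\mathcal A=\det P'',\qquad\mathcal B=\nabla P\cdot\adj(P'')\nabla P .
\]
The Gaussian curvature of a level set is $\mathcal B/|\nabla P|^{n+1}$, so $\mathcal B\not\equiv0$. The map $\nabla P$ is onto, so $\mathcal A\not\equiv0$ by Sard's theorem. We need the following form of the Besicovitch construction; compare \cite{Sa,Wo}.

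\begin{lemma}\label{lem-bes}
Let $I,I'$ be disjoint compact intervals, let $M\ge2$ be an integer, and put $\ep=M^{-M}$. There are $1/\ep$ functions $L_j(s)=c_j+a_js$, with $|a_j|+|c_j|\lesssim1$, that have the following properties. For $s\in I'$, the numbers $L_j(s)$ are $c\ep$-separated. For $s\in I$, they lie in a union of intervals of length at least $\ep$ and of total length $O(1/M)$. The constants depend only on $I$ and $I'$.
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_M$ be equally spaced across $I$, ordered towards $I'$. For $j\in\{0,\dots,M-1\}^M$ put $L_j(s)=\sum_{k=1}^Mj_kM^{-k}(s-s_k)$.

If $s\in I'$, then $|s-s_k|$ decreases with $k$. So if $j$ and $j'$ first differ at the place $k$, then
\[
|L_j(s)-L_{j'}(s)|\ge|s-s_k|\Big(M^{-k}-\sum_{l=k+1}^M(M-1)M^{-l}\Big)\ge\ep\dist(I,I').
\]
If $s\in I$, choose $k$ with $|s-s_k|\lesssim1/M$. The terms from the place $k$ on sum to $O(M^{-k})$, and the earlier terms take at most $M^{k-1}$ values.
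\end{proof}

\begin{proposition}\label{prop-kak}
Let $W_-^H\in\B(L^p)$ for some $p\in(1,\infty)\setminus\{2\}$. Suppose that $P(\xi_1)=P(\xi_2)=E_*$, that $\chi=1$ near $E_*$, that $t(\xi_1,\xi_2)\ne0$, and that $\mathcal{AB}\neq0$ at $\xi_1$ and $\xi_2$. Then $\mathcal A/\mathcal B$ has the same value at $\xi_1$ and $\xi_2$.
\end{proposition}

\begin{proof}
Near $\xi_i$, the map $\nabla P$ is a diffeomorphism, and $(E,\theta)=(P,\nabla P/|\nabla P|)$ are coordinates. Write $\nabla P=e^{\ell_i(E,\theta)}\theta$. Differentiating in $E$ gives $P''\partial_E\xi=(\partial_E\ell_i)\nabla P$ and $\nabla P\cdot\partial_E\xi=1$. Hence $\partial_E\ell_i=\mathcal A/\mathcal B$.

Suppose that the two values differ. Then there are small sets of directions $\Theta_1,\Theta_2$ on which $\sigma_i(\theta)=\partial_E\ell_i(E_*,\theta)$ takes values in disjoint compact intervals $I_1,I_2$. Put $p_1=p'$ and $p_2=p$. Apply Lemma \ref{lem-bes} with $M$ large, taking for $I$ the interval $I_i$ with $p_i<2$ and for $I'$ the other one. Fix nonzero bump functions $\alpha_i\ge0$ on $\Theta_i$ and $\beta\ge0$ on $[-1,1]$. Define $f_{ij}$, with Fourier support near $\xi_i$, and $F_{ij}$ by
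\[
\hat f_{ij}=\alpha_i(\theta)\,\beta\big((E-E_*-\ep a_j)/\ep^2\big),\qquad F_{ij}=\exp(-iTe^{\ep c_j}H_0)f_{ij}.
\]
Let $T\to+\infty$ with $M$ fixed. The amplitude $t$ is nearly constant on the supports, so \eqref{stat} and \eqref{delta} give
\[
\lim_{T\to\infty}|\<(I-W_-^H)F_{2j},F_{1j}\>|=2\pi\Big|\iint\delta(P(\xi)-P(\eta))\,t(\xi,\eta)\hat f_{1j}(\xi)\hat f_{2j}(\eta)\,d\xi\,d\eta\Big|\gtrsim\ep^2 .
\]
By stationary phase,
\[
T^{n/2}|F_{ij}(Tx)|\le C1_{\Omega_{ij}}(x)+O_M(T^{-1}\<x\>^{-N}),\qquad\Omega_{ij}=e^{\ep c_j}\nabla P(\supp\hat f_{ij}),
\]
with $C$ independent of $M$. Sum over $j$, and use that a bounded operator on $L^p$ extends to $L^p(\ell^2)$. The powers of $T$ cancel, and we obtain
\begin{equation}\label{MZ}
\ep\lesssim\prod_{i=1,2}\Big\|\Big(\sum_j1_{\Omega_{ij}}\Big)^{1/2}\Big\|_{p_i}.
\end{equation}

By Taylor's formula,
\[
\Omega_{ij}\subset\big\{e^{y+\ell_i(E_*,\theta)}\theta:\ \theta\in\Theta_i,\ |y-\ep L_j(\sigma_i(\theta))|\le C\ep^2\big\}.
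\]
So $\sum_j|\Omega_{ij}|\lesssim\ep$. If $p_i>2$, these sets have bounded overlap, and the factor in \eqref{MZ} is $O(\ep^{1/p_i})$. If $p_i<2$, their union has measure $O(\ep/M)$, and by H\"older's inequality the factor is $O(\ep^{1/p_i}M^{1/2-1/p_i})$. Thus $1\lesssim M^{-|1/p-1/2|}$, which is false for large $M$.
\end{proof}

\subsection{Rigidity of the symbol}
The proof of the next proposition starts from the classical ruling of solutions of $\det w''=0$ by straight lines.

\begin{proposition}\label{prop-rig}
If $\mathcal A/\mathcal B$ is a function of $P$ on a nonempty open subset of $\{\mathcal B\ne0\}$, then $P$ is homothetic.
\end{proposition}

\begin{proof}
\underline{\it Step 1: a Monge--Amp\`ere equation.} The polynomial form $(\mathcal B\,d\mathcal A-\mathcal A\,d\mathcal B)\wedge dP$ vanishes identically. For $E>E_1\gg1$, the set $\{P=E\}$ is a radial graph, and hence a connected analytic hypersurface. Its second fundamental form is definite at a point farthest from the origin, so $\mathcal B\ne0$ there. By analyticity, $\mathcal A=\sigma(E)\mathcal B$ on the whole level set, and $\sigma$ is analytic on $(E_1,\infty)$.

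Solve $\varphi''=-\sigma\varphi'$ with $\varphi'>0$, and put $w=\varphi(P)$ on $\{P>E_1\}$. Then
\[
\det w''=(\varphi')^n\big(\mathcal A+(\varphi''/\varphi')\mathcal B\big)=0 .
\]

\underline{\it Step 2: the lines.} On $\Omega=\{P>E_1,\ \mathcal B\neq0\}$, the form $w''$ is nondegenerate on $T_\xi=\nabla w(\xi)^\perp$. So there is a unique vector field $X$ on $\Omega$ with
\[
w''X=0,\qquad X\cdot\nabla w=1,
\]
namely $X=\adj(w'')\nabla w/((\varphi')^{n+1}\mathcal B)$. Let $L=dX$. Differentiation gives $Ly\cdot\nabla w=0$ and $w''(Ly,z)=-w'''(X,y,z)$. Thus $L$ maps into $T_\xi$ and is symmetric with respect to $w''$. In particular $w''(LX,z)=w''(X,Lz)=0$ for all $z$, so $LX=0$.

Hence the integral curves of $X$ are straight, and $\nabla w$ is constant along them. With $F=\varphi^{-1}$, we have for small $\tau$
\begin{equation}\label{lines}
P(\xi+\tau X(\xi))=F(w(\xi)+\tau),\qquad\nabla P(\xi+\tau X(\xi))=F'(w(\xi)+\tau)\nabla w(\xi).
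\end{equation}
So the analytic function $F$ is a polynomial, the range of $\varphi$ is a half-line $(\lambda_1,\infty)$, and \eqref{lines} holds for all $\tau\in\mathbb C$. Differentiating the second identity along $y\in T_\xi$ gives
\begin{equation}\label{focal}
P''(\xi+\tau X)(1+\tau L)y=F'(w+\tau)\,w''(\xi)y .
\end{equation}

Fix $\lambda>\lambda_1$. The set $\Omega_\lambda=\Omega\cap\{w=\lambda\}$ has full measure in its level set. For $\xi\in\Omega_\lambda$ put $q(\tau)=\det((1+\tau L)|_{T_\xi})$. By \eqref{focal}, every root of $q$ is a root of $F'(\lambda+\cdot)$. Since $q(0)=1$ and $\deg q\le d$, there are only finitely many possibilities for $q$, so $q$ is locally constant in $\xi$. After multiplication by a power of $\mathcal B$, its coefficients are analytic on the whole level set. Hence $q$ does not depend on $\xi\in\Omega_\lambda$.

\underline{\it Step 3: the volume.} Let $\lambda+\tau>\lambda_1$, so that $F'(\lambda+\tau)>0$. By \eqref{lines} and \eqref{focal}, the map $\xi\mapsto\xi+\tau X(\xi)$ sends $\Omega_\lambda$ into $\Omega_{\lambda+\tau}$ and preserves $\nabla w$ and $X$. It is therefore a bijection, whose inverse is given by $-\tau$. It multiplies the measure $dS/|\nabla w|$ by $q(\tau)>0$.

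Let $v(\tau)$ be the volume of $\{P\le F(\lambda+\tau)\}$. The coarea formula and the divergence theorem give
\[
v'(\tau)=v'(0)q(\tau),\qquad nv(\tau)=q(\tau)\int_{\Omega_\lambda}(\xi+\tau X)\cdot\nabla w\,\frac{dS}{|\nabla w|}=q(\tau)\big(nv(0)+\tau v'(0)\big).
\]
Thus $nv=(c+\tau)v'$ with $c=nv(0)/v'(0)$, and so $q(\tau)=(1+\tau/c)^d$.

\underline{\it Step 4: conclusion.} Let $\Gamma$ be a connected open piece of $\Omega_\lambda$ on which $w''|_{T_\xi}$ is definite. There $L|_{T_\xi}$ is diagonalizable, so it equals $1/c$ by Step 3. Hence $\xi-cX(\xi)$ is a constant $\xi_0$ on $\Gamma$. By \eqref{lines},
\[
P(\xi_0+rX(\xi))=F(\lambda-c+r),\qquad\xi\in\Gamma,\ r\in\R .
\]
So the homogeneous parts $P_k$ of $P(\xi_0+\cdot)$ are constant on the hypersurface $X(\Gamma)$. This hypersurface is transversal to the rays, and therefore $P_k^m=C_kP_m^k$ identically, with constants $C_k$.

The real irreducible factors of $P_m$ are homogeneous and can be taken positive on $\R^n\setminus0$. So $P_m=Q^l$, where $Q$ is a positive form and $l$ is the greatest common divisor of their multiplicities. By unique factorization, either $P_k=0$, or $m$ divides $kl$ and $P_k$ is a constant multiple of $Q^{kl/m}$. This proves \eqref{homo}.
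\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Sufficiency was proved in Section \ref{sec4}. Conversely, let $W_-^H\in\B(L^p)$ with $p\ne2$. By interpolation we may assume $1<p<\infty$.

Choose $\zeta\ne0$ with $\hat V(\zeta)\ne0$. The function $P(\eta+\zeta)-P(\eta)$ has opposite signs at $\eta=\pm R\zeta$ for large $R$. As $n\ge2$, it has a zero on every large sphere. By Lemma \ref{lem-high}, we get points $\xi_1=\eta+\zeta$ and $\xi_2=\eta$ of the same large energy, with $t\neq0$ on a neighborhood $U_1\times U_2$ of $(\xi_1,\xi_2)$.

The set $\mathcal E=P(U_2\cap\{\mathcal{AB}\ne0\})$ is open and dense in a neighborhood of this energy. By Proposition \ref{prop-kak}, $\mathcal A/\mathcal B$ is a function of $P$ on the nonempty open set $U_1\cap\{\mathcal{AB}\ne0\}\cap P^{-1}(\mathcal E)$. Proposition \ref{prop-rig} shows that $P$ is homothetic. The last assertion follows because $\chi(H_0)$ is bounded on every $L^p$.
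\end{proof}

\section{Appendix: the proof of Proposition \ref{prop-exp}}
We begin with an estimate for oscillatory integrals. The decomposition along Puiseux roots follows Phong and Stein \cite{PS}.

\begin{lemma}\label{lem-osc}
Let $d\in\{1,2\}$ and $q>2$, with $q<4$ if $d=2$. Let $\phi$ be real analytic near $0\in\R^d$, and let $|\det\phi''|^{1-q/2}$ be integrable near $0$. If $a$ is smooth and supported close enough to $0$, then $I(x)=\int e^{i(R\phi(z)-x\cdot z)}a(z)dz$ satisfies
\[
\|I\|_q^q\lesssim R^{d(1-q/2)+\ep},\qquad R\ge2.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be real on an interval of length at most $1$. Suppose that $|\psi''|\le R^C$ and that $\psi''$ has $O(1)$ intervals of monotonicity. Then
\begin{equation}\label{1D}
\Big\|\int e^{i(\psi(z)-xz)}A(z)dz\Big\|_{L^q(dx)}^q\lesssim R^\ep\big(\|A\|_\infty+\|A'\|_1\big)^{q-2}\int|A|^2|\psi''|^{1-q/2}dz .
\end{equation}
To see this, split the interval into $O(\log R)$ intervals on which $|\psi''|\le1$ or $|\psi''|\sim2^j$. On each of them, interpolate van der Corput's lemma with Plancherel's theorem. This settles the case $d=1$.

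Let $d=2$ and $\Phi=R\phi$. After a rotation, $\phi_{22}\not\equiv0$. By symmetry it suffices to consider $z_1>0$. By the Weierstrass and Puiseux theorems, each of $\phi_{22}$ and $\det\phi''$ is a unit times a power of $z_1$ times a product of factors $z_2-r_j(z_1)$. The $r_j$ are convergent Puiseux series. Let $c_j=\operatorname{Re}r_j$, and add $c_0=0$ to this list.

Insert smooth dyadic partitions of unity in $z_1$ and in each $\pm(z_2-c_j(z_1))$. The part where some scale is below $R^{-N}$ is negligible, by the Hausdorff--Young inequality. There remain $O(\log^CR)$ pieces. Fix a nonempty piece, on which $z_1\sim L$ and $|z_2-c_j|\sim w_j$, and keep the notation $a$, $I$ for it. Let $w$ be the smallest $w_j$, let $c$ be the corresponding $c_j$, and put $y=z_2-c(z_1)$.

A nonzero Puiseux series $g$ of order $e$ satisfies $|g|\sim L^e$ and $|g^{(i)}|\lesssim L^{e-i}$ for $z_1\sim L$. In particular $|c-c_j|\lesssim w_j$ for all $z_1\sim L$. It follows that $a$ is a uniformly smooth bump function of $(z_1/L,y/w)$. On a slightly enlarged piece,
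\[
|\Phi_{22}|\sim\beta,\qquad|\det\Phi''|\sim\kappa
\]
for some numbers $\beta,\kappa>0$. On the box $\{z_1\sim L,\ |y|\lesssim w\}$, the function $\Phi_{22}/\beta$ is uniformly smooth in $(z_1/L,y/w)$, and $|\det\Phi''|\lesssim\kappa$. Integrating $|\det\Phi''|^{1-q/2}$ over this box gives $Lw\kappa^{1-q/2}\lesssim R^{2-q}$. So it suffices to prove
\begin{equation}\label{goal}
\|I\|_q^q\lesssim R^{C\ep}Lw\kappa^{1-q/2}.
\end{equation}
Since $\|I\|_2^2\lesssim Lw$, this holds whenever $\|I\|_\infty\lesssim R^{C\ep}\kappa^{-1/2}$.

Expand in $y$ to write $\Phi=f(z_1)+yg(z_1)+\Psi(z_1,y)$, where $\Psi/(\beta w^2)$ is uniformly smooth in $(z_1/L,y/w)$. The functions $f/R$ and $g/R$ are fixed Puiseux series. So $g$ is monotone, and for some $D\ge0$ we have $|g'|\sim D$ and $|g''|\lesssim D/L$ when $z_1\sim L$. Now
\[
I(x)=\int e^{i(f-x_2c-x_1z_1)}\Big(\int e^{i(\Psi-(x_2-g)y)}a\,dy\Big)dz_1 .
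\]

\underline{\it Case $\beta w^2\ge R^\ep$.} Apply stationary phase in $y$. Up to $O(R^{-N})$,
\[
I=\beta^{-1/2}\int e^{i(\psi(z_1)-x_1z_1)}A\Big(\frac{z_1}L,\frac{x_2-g(z_1)}{\beta w}\Big)dz_1,
\]
where $A$ has bounded support and bounded $C^1$ norm. On the support of the amplitude, $|\psi''|=|\det\Phi''/\Phi_{22}|\sim\kappa/\beta$. As $g$ is monotone, the amplitude has total variation $O(1)$. Apply van der Corput's lemma on each interval where it is nonzero. This gives $\|I\|_\infty\lesssim\kappa^{-1/2}$.

\underline{\it Case $\beta w^2\le R^\ep$.} The inner integral equals $wA(z_1/L,\tau)$ with $\tau=w(x_2-g)$. Here $A$ and $\nabla A$ are $O(R^\ep\<R^{-\ep}\tau\>^{-N})$. So $\|I\|_\infty\lesssim R^{C\ep}wL'$, where $L'=\min\{L,1/(wD)\}$. If $\kappa w^2\lesssim R^{2\ep}(L')^{-2}$, then \eqref{goal} follows.

Suppose instead that $\kappa w^2\gg R^{2\ep}(L')^{-2}$. With derivatives taken in $(z_1,y)$, the original Hessian determinant equals $(\partial_1^2\Phi-c''\partial_y\Phi)\partial_y^2\Phi-(\partial_1\partial_y\Phi)^2$. Therefore, on the piece,
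\[
\kappa w^2\lesssim R^{2\ep}\big(\Gamma(z_1)+(L')^{-2}\big),\qquad\Gamma=|f''-gc''|+|c''|/w .
\]
Hence $\Gamma\gtrsim R^{-2\ep}\kappa w^2$ there. Values $|x_2|\ge R^C$ are negligible, by the decay of $A$. For the other $x_2$, apply \eqref{1D} with $\psi=f-x_2c$. This is allowed: either $c'''\equiv0$, or $f'''/c'''$ is monotone near $0$, so $\psi'''$ changes sign at most once. We have $\psi''=(f''-gc'')-\tau c''/w$. Since $q<4$,
\[
\int\<\tau\>^{-2}|\psi''|^{1-q/2}d\tau\lesssim\Gamma^{1-q/2}.
\]
Integrating in $x_2$ and then in $z_1$, we obtain $\|I\|_q^q\lesssim R^{C\ep}Lw^{q-1}(\kappa w^2)^{1-q/2}$, which is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-exp}]
Let $2<q<p_K$ and $b=\beta(\rho)$. We claim that
\begin{equation}\label{sup}
\int_{|x|\sim R}\ \sup_{R\le s\le2R}|u_b(s,x)|^q\,dx\lesssim R^{n-dq/2+\ep}.
\end{equation}
Granting this, Lemma \ref{lem-conc} gives $\int_R^{2R}\|u_b(s)\|_q^qds\lesssim R^{1+q\gamma_q+2\ep}$. So $\|u_b(s)\|_q\lesssim R^{\gamma_q+\ep}$ for some $s\in[R,2R]$. Taking $b=1$ on a large annulus and using \eqref{conv}, we get the same bound at $s=R$ for any given amplitude. Then Lemma \ref{lem-split} (ii) gives $p_\Sigma\ge q$, as required.

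Suppose that $\mathcal C=\{\rho\le1\}$ is convex. The theorem of Randol and Svensson \cite{Ra,Sv} states that, for a convex body with analytic boundary and $K^{1-q/2}\in L^1$, the function $\sup_{r>0}r^{(n+1)/2}|\widehat{1_{\mathcal C}}(r\theta)|$ belongs to $L^q(S^{n-1})$. This implies \eqref{sup}, because
\[
u_b(s,x)=-(2\pi)^{n/2}\int\partial_r\big(\beta(r)e^{-isr}\big)\,r^n\,\widehat{1_{\mathcal C}}(-rx)\,dr .
\]

Suppose finally that $n\le3$ and that $\mathcal C$ is not convex. If $n=3$, then $K$ changes sign, since a closed surface in $\R^3$ with $K\ge0$ is convex \cite{CL}. Hence $|K|^{-1}\notin L^1$, and so $q<4$. For $n=2,3$ we have $\sup_s|u_b(s,x)|\lesssim\int|\beta(r)||\hat\mu(rx)|dr$. Write small pieces of $\Sigma$ as graphs $z\mapsto(z,\phi(z))$. For $|x|\sim R$, the Fourier transform of such a piece is negligible unless $|x_n|\sim R$. Apply Lemma \ref{lem-osc} for each such $x_n$, and integrate in $x_n$. This gives \eqref{sup}.
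\end{proof}

\end{document}
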